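\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}

\title{Measurable 2-colorings of the plane without monochromatic\\ unit triangles are zebra colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all measurable 2-colorings of the plane with no monochromatic unit equilateral triangle: they consist of alternating strips, whose edges may wave within an explicit sharp bound. For measurable colorings, this proves the corrected form of a 1975 conjecture of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus. Using a recent rigidity theorem of OpenAI, we deduce two results on arbitrary 2-colorings. Any coloring that avoids the unit triangle contains all finite patterns of such a strip coloring, and the triangle is the only unit-distance cycle that two colors can avoid. The case of pentagons answers a question of Axenovich, Liu, and Sagdeev.
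\end{abstract}

\section{Introduction}

Euclidean Ramsey theory, initiated by Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{EGMRSS1,EGMRSS3}, asks which finite configurations appear in one color in every coloring of a Euclidean space. One of its first examples is negative: if half-open strips of width $\sqrt3/2$ are colored alternately red and blue, then no unit equilateral triangle is monochromatic. It was conjectured in \cite{EGMRSS3} that this is the only such coloring, apart from the colors on the edges of the strips. Jel\'inek, Kyn\v{c}l, Stola\v{r}, and Valla \cite{JKSV} found that the edges can be bent, and proved that there are no further examples with polygonal color classes. Measurable colorings were studied by Shkredov \cite{Shk}, but to our knowledge no classification beyond the polygonal case was known.

We identify $\R^2$ with $\C$, and write $S$ for the unit circle, $S(x)=x+S$, and $\omega=e^{i\pi/3}$. A \emph{triangle} always means a set $\{x,x+u,x+\omega u\}$ with $u\in S$. Call $h\colon\R\to\R$ \emph{admissible} if
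\begin{equation}\label{eq:adm}
|h(s+t)-h(s)|\le\lambda(t):=\sqrt{1-(t-\tfrac12)^2}-\tfrac{\sqrt3}{2}\qquad\text{for all } s\in\R,\ t\in[0,1].
\end{equation}
Such a function is $1$-periodic and $1/\sqrt3$-Lipschitz. Let $L_0$ be its graph and $L_n=L_0+n\omega$. A 2-coloring is a \emph{zebra coloring} if, after an isometry and for some admissible $h$, the open strips between consecutive curves $L_n$ are alternately red and blue. Nothing is required on the curves. These are essentially the zebra-like colorings of \cite{JKSV}, and $h=0$ gives the straight strips.

\begin{Theorem}\label{thm:zebra}
Every Lebesgue measurable 2-coloring of the plane with no monochromatic triangle is a zebra coloring. Conversely, every admissible function gives a zebra coloring with no monochromatic triangle.
\end{Theorem}

Without measurability, zebra colorings still account for the finite patterns that must occur.

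\begin{Theorem}\label{thm:patterns}
For every 2-coloring $\phi$ of the plane with no monochromatic triangle, there is a zebra coloring $\zeta$ with the following property. For every finite set $P$ in the open strips of $\zeta$, there is an isometry $\gamma$ such that $\phi(\gamma x)=\zeta(x)$ for all $x\in P$.
\end{Theorem}

Our last result concerns the unit-distance graphs studied by Axenovich, Liu, and Sagdeev \cite{ALS}. Let $\CC_k$ be the family of $k$-point sets in the plane whose unit distances form exactly a $k$-cycle. We write $\R^2\xrightarrow{r}\mathcal F$ if every $r$-coloring of the plane has a monochromatic congruent copy of a member of $\mathcal F$. It was shown in \cite{ALS} that $\R^2\xrightarrow{2}\CC_k$ for even $k\ge6$ (see \cite{AAS} for more colors), and that sufficiently long odd cycles are unavoidable if chords are allowed. Moore and Sagdeev \cite{MS} settled $k=4$ by a computer search. Both papers ask about the pentagon; see \cite[Question~3]{ALS} and \cite[Problem~2]{MS}.

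\begin{Theorem}\label{thm:cycles}
$\R^2\xrightarrow{2}\CC_k$ for every odd $k\ge5$. Consequently, $\R^2\xrightarrow{2}\CC_k$ if and only if $k\ne3$.
\end{Theorem}

The proof of Theorem~\ref{thm:zebra} uses only classical tools. As in \cite{Fal,JKSV}, we examine unit circles centered at boundary points. We control them through the height function of a 2-colored triangular lattice, which goes back to Bl\"ote and Hilhorst \cite{BH}. Theorems~\ref{thm:patterns} and~\ref{thm:cycles} also rely on one theorem from the preprint \cite{OAI}, quoted as Lemma~\ref{lem:rigidity}. No computer search is involved.

\section{Proof of Theorem~\ref{thm:zebra}}

We encode red by $1$ and blue by $-1$, and for later use we allow intermediate values. For a measurable $f\colon\C\to[-1,1]$, put
\[
\Delta_f(x,u)=1+f(x)f(x+u)+f(x+u)f(x+\omega u)+f(x+\omega u)f(x).
\]
We have $2(1+ab+bc+ca)=(1+a)(1+b)(1+c)+(1-a)(1-b)(1-c)$. So $\Delta_f\ge0$, with equality exactly when $f$ takes both values $1$ and $-1$ on the triangle. Call $f$ a \emph{weak coloring} if $\Delta_f=0$ almost everywhere on $\C\times S$. Since translation is continuous in $L^1_{\rm loc}$, we then have $\Delta_f(\cdot,u)=0$ almost everywhere for \emph{every} $u$.

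\medskip\noindent
If $f$ is a weak coloring, then up to a null set
\begin{enumerate}
\item the two color classes are open, with a common boundary $\Gamma$ (Lemma~\ref{lem:open}), and
\item $\Gamma$ contains unit triangular lattices in only finitely many directions (Lemma~\ref{lem:finite}), so
\item the coloring lifts to integer height functions (Lemma~\ref{lem:height}), which force
\item $\Gamma$ to consist of periodic curves (Lemma~\ref{lem:curves}), arranged as in a zebra coloring (Lemma~\ref{lem:weak}).
\end{enumerate}

\begin{Lemma}\label{lem:open}
Let $f$ be a weak coloring. There are disjoint open sets $R,B$ such that $f=1$ a.e.\ on $R$, $f=-1$ a.e.\ on $B$, and $\Gamma=\C\setminus(R\cup B)$ is null and equals $\overline R\cap\overline B$. Moreover, for some $\varepsilon>0$, every unit disk contains a point at distance at least $2\varepsilon$ from $\Gamma$.
\end{Lemma}

\begin{proof}
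We may assume that $f$ is Borel. Let $\varphi=1$ where $f=1$, and $\varphi=-1$ elsewhere. Let $Z$ be the set of $x$ such that $\varphi(x+\omega u)=-\varphi(x+u)$ for almost every $u\in S$.

We first show that $Z$ is null. Otherwise we may assume that $0$ is a density point of $Z$. Fix $u\in S$, and choose $y$ and $z$ independently and uniformly in the disks of radius $\delta$ about $u$ and $\omega u$. By the inverse function theorem, there are unique $v_1,v_2\in S$ near $u$ with $z=y-2v_1+(1+\omega)v_2$. Put $x_1=y-v_1$ and $x_2=y-2v_1+v_2$. Each pair $(x_j,v_j)$ has an absolutely continuous law, and $x_j$ has density $O(\delta^{-2})$ supported within $O(\delta)$ of $0$. So with probability $1-o(1)$ as $\delta\to0$, uniformly in $u$, we have $x_1,x_2\in Z$ and
\[
\varphi(y)=\varphi(x_1+v_1)=-\varphi(x_1-v_1)=-\varphi(x_2-v_2)=-\varphi(x_2+\omega v_2)=-\varphi(z).
\]
Let $\varphi_\delta$ be the average of $\varphi$ over disks of radius $\delta$. For small $\delta$ we get $\varphi_\delta(u)\varphi_\delta(\omega u)<0$ for all $u\in S$, which is impossible for a continuous function. Thus $Z$ is null. Almost every point with $|f|<1$ lies in $Z$, so $|f|=1$ almost everywhere.

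Let $R^*$ and $B^*$ be the sets of density points of $\{f=1\}$ and $\{f=-1\}$. Considering small translates of a triangle gives the following rule.
\begin{equation}\label{eq:force}
\text{If two vertices of a triangle lie in one of $R^*,B^*$, then the third lies in the other.}
\end{equation}
Since $Z$ is null, almost every point $x$ has a set of $u$ of positive measure for which $x+u$ and $x+\omega u$ both lie in $R^*$ or both lie in $B^*$. By Fubini's theorem, for almost every $x$ the same holds at almost every point of $S(x)$. Take such an $x$, say in $R^*$. By \eqref{eq:force}, there are $u,v,w\in S$ with $x+u,x+\omega u\in B^*$ and
\begin{equation}\label{eq:four}
x+u+v,\quad x+u+\omega v,\quad x+\omega u+w,\quad x+\omega u+\omega w\ \in R^*,
\end{equation}
and we may assume that $v/u$ and $w/u$ are not powers of $\omega$. Replace $x$ by any $x'$ with $|x'-x|<\delta$, and replace $u,v,w$ by independent uniform points $u',v',w'$ of arcs of length $\delta$ around them. Each of the four points in \eqref{eq:four} then has density $O(\delta^{-2})$, supported within $O(\delta)$ of its original position. So for small $\delta$, independent of $x'$, all four lie in $R^*$ with probability at least $1/2$. Applying \eqref{eq:force} three times gives $x'\in R^*$. Hence the interiors $R$ of $R^*$ and $B$ of $B^*$ cover almost all of the plane. An open disk that misses $B$ is almost entirely red, so it lies in $R$, and similarly with the colors exchanged. Thus $\Gamma=\overline R\cap\overline B$.

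Suppose that the last assertion fails. Then there are translates $f_n$ of $f$ whose boundaries come within $1/n$ of every point of the unit disk about $0$. Pass to a weak-$*$ limit $f_\infty$. For each $m\in\Z$, the operator $\psi\mapsto\int_Su^m\psi(\cdot+u)\,du$ has a Fourier multiplier that tends to $0$ at infinity. So it maps $(f_n)$ to a sequence converging in $L^2_{\rm loc}$. Therefore $f_n(x)f_n(x+u)\to f_\infty(x)f_\infty(x+u)$ weak-$*$ on $\C\times S$. Each product in $\Delta$ has this form after a change of variables, so $f_\infty$ is a weak coloring. In particular $|f_\infty|=1$ almost everywhere, and hence $f_n\to f_\infty$ in $L^2_{\rm loc}$. Choose $x$ in the unit disk, $u,v,w$ and $\delta$ for $f_\infty$ as in the previous paragraph. The four densities are bounded, so for large $n$ the corresponding probability for $f_n$ is at least $1/4$ for all $x'$. Then the disk of radius $\delta$ about $x$ misses the boundary of $f_n$, a contradiction.
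\end{proof}

From now on, fix $f,R,B,\Gamma,\varepsilon$ as in Lemma~\ref{lem:open}, with $f=1$ on all of $R$ and $f=-1$ on all of $B$. Neither $R$ nor $B$ contains a triangle. Let $\Lambda=\Z[\omega]$ be the triangular lattice.

\begin{Lemma}\label{lem:finite}
There are only finitely many $v\in S$ such that $\Gamma$ contains a translate of $v\Lambda$.
\end{Lemma}

\begin{proof}
Choose a real $\Lambda$-periodic trigonometric polynomial $P$ with mean zero such that $P(z)\ge1$ whenever $\dist(z,\Lambda)\ge\varepsilon$. Suppose that $x_j+v_j\Lambda\subset\Gamma$ for infinitely many distinct $v_j$, and put $P_j(z)=P((z-x_j)/v_j)$. The frequency sets of the $P_j$ are distinct rotations of a finite set not containing $0$, so after passing to a subsequence they are pairwise disjoint. Then $(P_1+\dots+P_m)^2$ has mean value $O(m)$. But it is at least $m^2$ wherever $\dist(z,\Gamma)\ge\varepsilon$, and this set has positive lower density by Lemma~\ref{lem:open}.
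\end{proof}

Fix a nonempty finite set $V\subset S$ with $\omega V=V$ that contains all these directions. An \emph{arc} is a component of $S\setminus V$. For $z,z'\notin\Gamma$, let $d(z,z')$ be $1$ if their colors differ and $0$ otherwise.

\begin{Lemma}\label{lem:height}
For each arc $I$ there are an even integer $e_I$ and a locally constant function $N_I\colon\C\setminus\Gamma\to\Z$ such that $f=(-1)^{N_I}$, $N_{\omega I}=-N_I$, and
\begin{equation}\label{eq:height}
N_I(z+u)-N_I(z)=e_I+d(z,z+u)\qquad\text{for } u\in I \text{ and } z,z+u\notin\Gamma.
\end{equation}
Moreover, there is $\delta>0$ such that $|N_I(z)-N_I(z')|\le1$ whenever $|z-z'|<\delta$.
\end{Lemma}

\begin{proof}
Fix one arc $I$ from each orbit under multiplication by $\omega$. Let $M\cong\C\times I$ be the space of placements $g(a)=x+ua$ of $\Lambda$, with $x\in\C$ and $u\in I$. By the choice of $V$, the open sets $M_a=\{g:g(a)\notin\Gamma\}$, $a\in\Lambda$, cover $M$. Call $g$ \emph{generic} if it lies in all of them. Generic placements are dense.

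For generic $g$, give each directed edge $a\to a+w$, where $w\in\{1,\omega^2,\omega^4\}$, the weight
\[
3\,d(g(a),g(a+w))-2,
\]
and give the reversed edge the opposite weight. Each lattice triangle has exactly one monochromatic edge, so the weights around it add up to $0$. Hence the total weight $c_{ab}(g)$ of a lattice path from $a$ to $b$ does not depend on the path. We claim that $c_{ab}$ extends to a locally constant function on $M_a\cap M_b$.

First let $a',b'$ be adjacent lattice points, and let $F=M\setminus(M_{a'}\cup M_{b'})$, a closed nowhere dense set. Then $U\setminus F$ is connected for every connected open $U\subset M$. Indeed, the infinitesimal rotations about $g(a')$ and $g(b')$, together with their Lie bracket, span the tangent space at $g$. By the Chow--Rashevskii theorem, any two points of $U\setminus F$ are joined inside $U$ by finitely many successive rotations about the current position of $a'$ or of $b'$. An arbitrarily small translation of this path moves all its centers of rotation off $\Gamma$. The translated path avoids $F$, and its ends can be rejoined to the original ones in the open set $U\setminus F$.

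Now take a connected open set $U\subset M_a\cap M_b$ and a lattice path from $a$ to $b$. Let $O$ be the set of $g\in U$ for which no lattice edge meeting this path has both ends mapped into $\Gamma$. By the previous paragraph, applied finitely many times, $O$ is connected. If $g\in O$, each vertex of the path that $g$ maps into $\Gamma$ can be bypassed through its six neighbors. The resulting path is mapped into $R\cup B$, so $c_{ab}$ is constant on the generic placements near $g$. It is therefore constant on all generic placements in $U$, proving the claim.

By density, $c_{ab}+c_{ba'}=c_{aa'}$ wherever all three are defined. These transition functions define a covering space of $M$ with fiber $\Z$, which has a section because $M$ is simply connected. So there are locally constant $H_a\colon M_a\to\Z$ with $H_b-H_a=c_{ab}$, unique up to a common additive constant. The set of $g$ with a given value of $g(a)$ is connected, so $H_a(g)=\eta_a(g(a))$ for a locally constant $\eta_a\colon\C\setminus\Gamma\to\Z$. For $r\in\Lambda$, the family $(\eta_{a+r})_a$ solves the same equations as $(\eta_a)_a$. Hence $\eta_{a+r}-\eta_a$ is a constant $\ell(r)$, additive in $r$. With $\eta=\eta_0$ and $m_w=-\ell(w)-2$, we obtain
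\begin{equation}\label{eq:eta}
\eta(z+uw)-\eta(z)=m_w+3\,d(z,z+uw),\qquad m_1+m_{\omega^2}+m_{\omega^4}=-6,
\end{equation}
for $u\in I$, $w\in\{1,\omega^2,\omega^4\}$ and $z,z+uw\notin\Gamma$.

The set $I+\omega^2I+\omega^4I$ contains a disk of some radius $\delta$ about $0$. So if $z,z'\notin\Gamma$ and $|z-z'|<\delta$, there is a path from $z$ to $z'$ with one step from each of these three arcs. After a small translation its vertices avoid $\Gamma$, and \eqref{eq:eta} gives
\[
\eta(z')-\eta(z)\le-6+9=3,\qquad \eta(z')-\eta(z)\equiv3\,d(z,z')\pmod 6.
\]
Since $\C\setminus\Gamma$ is dense, we may add a constant so that $\eta\equiv0\pmod 6$ on $R$ and $\eta\equiv3\pmod6$ on $B$. Then each $m_w$ is divisible by $6$. Put $N_{\omega^jI}=(-1)^j\eta/3$. For even $j$, \eqref{eq:height} is \eqref{eq:eta}. For odd $j$, it is \eqref{eq:eta} with the two points exchanged.
\end{proof}

Near a point $x\in\Gamma$, the function $N_I$ therefore takes exactly two values, one on each color. For $u\in I$, let $\sigma(x,u)\in\{\pm1\}$ be the color with the larger value. Then $\sigma$ is locally constant on $\Gamma\times(S\setminus V)$, and $\sigma(x,\omega u)=-\sigma(x,u)$. If $x+u\notin\Gamma$, then \eqref{eq:height} for $z$ near $x$ shows that $\sigma(x,u)$ is the color of $x+u$. So in all cases
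\begin{equation}\label{eq:sigma}
x+u\in\overline R\ \text{ if }\sigma(x,u)=1,\qquad x+u\in\overline B\ \text{ if }\sigma(x,u)=-1.
\end{equation}
Call $v\in V$ a \emph{switch} of $x$ if $\sigma(x,\cdot)$ changes sign at $v$. The set of switches of $x$ is nonempty, invariant under multiplication by $\omega$, and locally constant in $x$. In particular, we may speak of the switches of a component of $\Gamma$.

\begin{Lemma}\label{lem:curves}
Every bounded set meets finitely many components of $\Gamma$. If $L$ is a component and $v$ is a switch of $L$, then $L+v$ is a component, and $L$ is the graph of a $1/\sqrt3$-Lipschitz function over one of the lines $\R\omega^jv$. Moreover, $L$ is invariant under a nonzero translation.
\end{Lemma}

\begin{proof}
Let $I,I'$ be the two arcs that end at $v$. By continuity, \eqref{eq:height} holds with $u=v$ for both. So $J=N_I-N_{I'}$ satisfies $J(z+v)-J(z)=e_I-e_{I'}$. A point $x$ lies in $\Gamma$ and has the switch $v$ exactly when $J$ is nonconstant in every neighborhood of $x$. The set of such points is thus invariant under translation by $\pm v$. The same applies to $\omega v$, so this set is invariant under $v\Lambda$. In particular, $L+a$ is a component for all $a\in v\Lambda$.

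Fix $y\in L$ and $w\in\{v,\omega^2v,\omega^4v\}$. For $y'\in\Gamma$ near $y$, the point $y'-w$ lies in $\Gamma$ and has the switch $w$. By \eqref{eq:sigma}, the circle $S(y'-w)$ leaves $y'$ within $\overline R$ in a direction $t_w\in\{\pm iw\}$. This direction is determined by $\sigma(y'-w,\cdot)$, so it does not depend on $y'$. Hence $\dist(z+st_w,\overline R)=o(s)$ as $s\downarrow0$ for every $z\in\overline R$ near $y$. Comparing an arbitrary point near $y$ with a nearest point of $\overline R$, we see that $\dist(\cdot,\overline R)$ has nonpositive upper derivative in the direction $t_w$. So near $y$ this function is nonincreasing in every direction of the convex cone spanned by the three vectors $t_w$.

This cone is not the whole plane, since $y\in\overline R\cap\overline B$. So it has angle $2\pi/3$, and its axis is one of the $t_w$. It follows that near $y$ the set $\overline R$ is the epigraph of a $1/\sqrt3$-Lipschitz function over the line perpendicular to this axis, and $\Gamma$ is its graph. This gives the first assertion. The axis is locally constant along the closed connected set $L$, so $L$ is a graph over the whole line.

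Finally, as $L$ is unbounded, $L+a$ meets the unit disk for infinitely many $a\in v\Lambda$. Two of these components coincide, which gives a period.
\end{proof}

\begin{Lemma}\label{lem:weak}
Every weak coloring agrees almost everywhere with a zebra coloring.
\end{Lemma}

\begin{proof}
Two periodic curves with nonparallel periods intersect. So after a rotation, all components of $\Gamma$ have horizontal periods, and they are linearly ordered from bottom to top. There are finitely many between any two of them, and there are arbitrarily high and low ones by Lemma~\ref{lem:curves}. List them in order as $L_n$, $n\in\Z$, and let $y_n$ be the largest imaginary part of a point of $L_n$. Then $(y_n)$ is strictly increasing, and $T=\{y_n:n\in\Z\}$ has no accumulation point. Let $\Sigma_n$ be the closed strip between $L_n$ and $L_{n+1}$. The interiors of these strips are monochromatic, and their colors alternate because $\Gamma=\overline R\cap\overline B$.

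For $u\notin V$, \eqref{eq:sigma} shows that the connected set $L_n+u$ lies in a single strip $\Sigma_m$, whose color is $\sigma(L_n,u)$. Comparing highest points gives
\begin{equation}\label{eq:top}
y_m\le y_n+\operatorname{Im}u\le y_{m+1}.
\end{equation}
Consequently, for $|\theta|<\pi/2$, the direction $e^{i\theta}$ is a switch of $L_n$ if and only if $y_n+\sin\theta\in T$. Taking $\theta=0$, we see that $1$, and hence every power of $\omega$, is a switch of every $L_n$. Thus $L_n+1=L_n$ and $T\pm\sqrt3/2=T$.

Suppose that the smallest gap $y_{n+1}-y_n$ is less than $\sqrt3/2$. By periodicity it is at most $\sqrt3/4$, so it equals $\sin\theta$ with $0<\theta<\pi/6$. Then $e^{i\theta}$ is a switch of $L_n$, and so is $\omega e^{i\theta}$. Hence $T$ contains both $y_n+\sin(\pi/3)$ and $y_n+\sin(\theta+\pi/3)$. Their difference is positive and at most $\frac12\sin\theta$, a contradiction. So all gaps equal $\sqrt3/2$, and $L_{n+1}=L_n+\omega$.

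Apply Lemma~\ref{lem:curves} with $v=1$. Since $L_0$ has a horizontal chord, it is the graph of a $1$-periodic function $h$ over the real line. Let $u=e^{i\theta}\notin V$ with $\pi/3<\theta<2\pi/3$. By \eqref{eq:top}, $L_0+u$ lies in $\Sigma_1$, so it is weakly above $L_1=L_0+\omega^2$. Now $u-\omega^2=t+i\lambda(t)$ for $t=\cos\theta+\frac12$. Hence $h(s+t)\le h(s)+\lambda(t)$, and by continuity this holds for all $t\in[0,1]$. Replacing $(s,t)$ by $(s+t,1-t)$ gives the other half of \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zebra}]
A measurable coloring with no monochromatic triangle is a weak coloring, so it agrees almost everywhere with a zebra coloring. Let $X$ be the null set of points in the open strips where they disagree, and suppose $z\in X$. For $u$ near $\omega$, both $z+u$ and $z+\omega u$ lie in the next open strip, so one of them lies in $X$. Thus $X\cap S(z)$ is not null in $S(z)$, for any $z\in X$. On the other hand, $\{(u,u')\in S\times S:z+u+u'\in X\}$ is null. So for almost every $u$ the set $X\cap S(z+u)$ is null in $S(z+u)$, and hence $z+u\notin X$. This contradiction shows that $X$ is empty.

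For the converse, let $h$ be admissible, let $H$ be its closed epigraph, and let $n(z)$ be the largest $n$ with $z\in H+n\omega$. Color $z$ by the parity of $n(z)$. We have $n(z\pm1)=n(z)$ and $n(z+\omega)=n(z+\omega^2)=n(z)+1$. Also $n(z+a)\ge n(z)$ if $a=t+i\lambda(t)$, or if $a$ lies in the cone
\[
W=\{re^{i\theta}:r\ge0,\ \pi/6\le\theta\le5\pi/6\}.
\]
Every triangle can be traversed by the steps $u$ and $\omega^2u$, in some order, where $0\le\arg u\le\pi/3$. The vectors $u-1$, $\omega-u$, $\omega^2u+1$ and $\omega^2-\omega^2u$ lie in $W$, so each step raises $n$ by $0$ or $1$. The two steps add up to $\omega u=\omega^2+t+i\lambda(t)$ for some $t\in[0,1]$, so together they raise $n$ by at least $1$. Hence one of them changes the color.
\end{proof}

\section{Proofs of Theorems~\ref{thm:patterns} and~\ref{thm:cycles}}

Following \cite{OAI} (see also \cite{KKV}), we average an arbitrary coloring over isometries and take the continuous part of the resulting random coloring. For Theorem~\ref{thm:patterns}, this part is a weak coloring. For Theorem~\ref{thm:cycles}, we show that its majority color is a weak coloring with no pentagons.

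Let $E\subset\C$ be the field of algebraic numbers, regarded as a discrete additive group. Let $\widehat E$ be its compact dual group, and let $C\subset\widehat E$ be the set of characters that are continuous in the Euclidean topology. Let $G$ be the group of motions $z\mapsto uz+a$ with $u\in E\cap S$ and $a\in E$.

\begin{Lemma}[{OpenAI \cite[Theorem~2.3]{OAI}}]\label{lem:rigidity}
If a Borel probability measure $\nu$ on $\widehat E$ is invariant under all rotations by $u\in E\cap S$ and $\nu(C)=0$, then $\nu$ is the Haar measure.
\end{Lemma}

Suppose that $G$ acts on a probability space, preserving the measure. A \emph{field} is a bounded family of real random variables $f(x)$, indexed by $E$ or by $\C$, such that each $\gamma\in G$ carries $f(x)$ to $f(\gamma x)$. A random variable is \emph{regular} if its translates by $a\in E$ tend to it in $L^2$ as $|a|\to0$.

\begin{Lemma}\label{lem:field}
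For every field $f$ on $E$ there is a uniformly $L^2$-continuous field $\bar f$ on $\C$ such that the variables $\tilde f(x)=f(x)-\bar f(x)$, $x\in E$, are orthogonal to each other and to all regular variables. The map $f\mapsto\bar f$ is linear and monotone, and it fixes constants.
\end{Lemma}

\begin{proof}
Apply the spectral theorem to the action of $E$ on $L^2$, and let $\bar f(x)$ be the spectral projection of $f(x)$ onto $C$. This projection commutes with $G$, so $\bar f$ is a field. It is uniformly $L^2$-continuous by dominated convergence, and so it extends to $\C$. The spectral measure of $\tilde f(0)$ is rotation invariant and vanishes on $C$. By Lemma~\ref{lem:rigidity} it is a multiple of the Haar measure, so the $\tilde f(x)$ are pairwise orthogonal.

Let $a_j\to0$ be distinct elements of $E$. If $q$ is regular, then invariance and Bessel's inequality give $\E[\tilde f(x)q]=\lim_j\E[\tilde f(x+a_j)q]=0$. Also $\bar f(x)$ is the $L^2$-limit of $\frac1m\sum_{j\le m}f(x+a_j)$, which gives the last assertion.
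\end{proof}

We always use a jointly measurable version of $\bar f$, which exists by $L^2$-continuity.

Now let $\phi$ be any 2-coloring of the plane. The isometry group of the plane is solvable, so as a discrete group it has a two-sided invariant mean. Assign to each coloring of a finite set the mean of the set of $\gamma$ for which $\phi\circ\gamma$ extends it. By Kolmogorov's extension theorem, this defines a random coloring of $\C$ whose law is invariant under all isometries. We call it the \emph{average} of $\phi$. Every finite pattern that has positive probability occurs in $\phi$, up to an isometry.

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
Let $f$ be the average of $\phi$, with values $\pm1$. By Lemma~\ref{lem:field}, $\E[f(x)f(y)]=\E[\bar f(x)\bar f(y)]$ for distinct $x,y\in E$. Hence $\E\,\Delta_{\bar f}(x,u)=0$ for algebraic $x,u$, and by continuity for all $x,u$. So almost surely $\bar f$ is a weak coloring, and it agrees almost everywhere with a zebra coloring by Lemma~\ref{lem:weak}. In particular $\E\,\bar f(x)^2=1$, so $f=\bar f$ on $E$. Two points at distance at most $2\delta$ are both at distance $\delta$ from a third, so their values under $f$ differ in $L^2$ by at most $2\|f(0)-f(\delta)\|_2$. This tends to $0$ along rational $\delta\to0$. Therefore $f(x)=\bar f(x)$ almost surely, for each $x\in\C$.

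Consider the events of the form ``$\bar f=s_j$ almost everywhere on $D_j$ for $j=1,\dots,m$'', where $s_j=\pm1$ and the $D_j$ are open disks with rational centers and radii. There are countably many. Choose an outcome that lies in none of the null ones and for which $\bar f$ agrees almost everywhere with a zebra coloring $\zeta$. Given points $x_1,\dots,x_m$ in the open strips of $\zeta$, choose such disks $D_j\ni x_j$ on which $\zeta$ is constant. The corresponding event has positive probability. On it, $f(x_j)=\bar f(x_j)=\zeta(x_j)$ almost surely, by $L^2$-continuity. So this pattern occurs in $\phi$.
\end{proof}

Cycles are not detected by pair correlations. The next lemma deals with this by recording the ends of monochromatic two-edge paths in a new field, and applying Lemma~\ref{lem:field} a second time. Compressing paths in this way is reminiscent of the counting of 5-cycles in sparse graphs in \cite{CFSZ}.

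\begin{Lemma}\label{lem:pivot}
Let $k\ge5$ be odd, and suppose that $\phi$ has no red member of $\CC_k$. Let $f$ be the indicator of red in the average of $\phi$, and let $p=\bar f$. Let $c_1,\dots,c_m$ be pairwise at distance $1$, where $m\in\{2,3\}$. If $0<|a-c_j|<2$ and $|a-b_j|=|b_j-c_j|=1$ for all $j$, then almost surely
\begin{equation}\label{eq:pivot}
p(a)\,p(c_1)\cdots p(c_m)\,\bigl(p(b_1)+\dots+p(b_m)-1\bigr)_+=0.
\end{equation}
\end{Lemma}

\begin{proof}
By continuity the law of $p$ is invariant under all rotations and translations, so we may assume $c_j\in E$. Fix an invariant mean on $G$. For $\gamma\in G$, call the points of $\gamma(k\Z[i])$ \emph{pivots}. The mean over $\gamma$ of the sum of a compactly supported continuous function over the pivots is a nonzero, positive, translation invariant functional. So it is a multiple of the Lebesgue integral. Thus the set of $\gamma$ having a pivot in a given set has mean zero if that set is compact and null, and positive mean if it is open and nonempty.

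Fix a continuous $\psi\colon(0,2)\to[0,1]$ with compact support that equals $1$ near every $|a-c_j|$. A point $x$ has at most one pivot $a'$ with $0<|x-a'|<2$. If it has one, let $b^+$ and $b^-$ be the points of $S(a')\cap S(x)$ to the left and to the right of the line from $a'$ to $x$, and put
\[
F^\pm(x)=\psi(|x-a'|)f(a')f(b^\pm)f(x),\qquad Q^\pm(x)=\psi(|x-a'|)f(a')p(b^\pm)\qquad(x\in E).
\]
Otherwise put $F^\pm(x)=Q^\pm(x)=0$. Taking the mean over $\gamma$ of the finite-dimensional distributions of $(f,p,F^\pm,Q^\pm)$, tested against continuous functions, gives a $G$-invariant joint law. Denote its expectation by $\E^*$. Under this law $(f,p)$ has its original distribution, each $Q^\pm(x)$ is regular, and $0\le\bar F^\pm\le p$. Choose the sign according to the side on which $b_j$ lies, and write $F_j,Q_j$ for the corresponding fields. Let $\mathcal A$ be the $\sigma$-algebra generated by all $p(c_l)$ and $Q_l(c_l)$. We claim that
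\begin{align}
\E^*[\bar F_j(c_j)\mid\mathcal A]&=Q_j(c_j)\,p(c_j),\label{eq:claim1}\\
\bar F_j(c_j)\,\bar F_l(c_l)&=0\quad\text{almost surely, for } j\ne l.\label{eq:claim2}
\end{align}

To prove \eqref{eq:claim1}, let $q$ be a continuous function of the generators of $\mathcal A$. It is regular, so it suffices to show that $\E^*[(F_j(c)-Q_j(c)p(c))q]=0$, where $c=c_j$. Fix $\gamma$ with a pivot $a'$ such that $0<|a'-c|<2$, and let $b$ be the relevant point $b^\pm$. No other pivot enters $q$, because $k\ge5$. Let $q'$ be obtained from $q$ by replacing $f(a')$ with $1$. The expectation for this $\gamma$ is $\psi(|c-a'|)$ times
\begin{equation}\label{eq:error}
\E[f(a')\tilde f(b)\,p(c)q']+\E[f(a')f(b)\tilde f(c)\,q'].
\end{equation}
Here $q'$ is a fixed continuous function of finitely many values of $\psi$ and of values of $p$ at a bounded distance from $b$. So the images of $q'$ and $p(c)q'$ under motions that send $b$ into the closed unit disk lie in a compact set $\mathcal K\subset L^2$, independent of $\gamma$. Let $\delta>0$. By Bessel's inequality and compactness, all but finitely many $v\in E\cap S$ satisfy
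\[
|\E[f(0)\tilde f(v)r]|<\delta\quad\text{and}\quad|\E[f(-1)f(0)\tilde f(v)r]|<\delta\qquad\text{for all } r\in\mathcal K.
\]
We can move $(a',b)$ to $(0,v)$ for any $v$, so the first term of \eqref{eq:error} is zero. Moving $(a',b)$ to $(-1,0)$ shows that the second term has absolute value less than $\delta$, unless $|a'-c|$ takes one of finitely many values. The exceptional $\gamma$ have mean zero, and \eqref{eq:claim1} follows.

Suppose that \eqref{eq:claim2} fails. Put $n=k-4$, $f_0=F_j$, $f_n=F_l$, and $f_t=f$ for $0<t<n$. As $n$ is odd, there is a walk $x_0,\dots,x_n$ from $c_j$ to $c_l$ that alternates between these two points. Since $\bar F^\pm\le p$, we have $\E^*\prod_t\bar f_t(x_t)>0$. By continuity, we may perturb the walk to distinct points of $E$ whose unit distances form exactly a path. We now remove the bars one at a time, keeping both properties. The first bar can be removed because the other factors are regular. For $t\ge1$, rotate $x_t,\dots,x_n$ about $x_{t-1}$ by a sequence of distinct algebraic rotations tending to the identity. The barred factors converge in $L^2$, while $\tilde f_t(x_t)$ tends weakly to $0$. So the bar on $f_t$ can be removed after one of these rotations. In the end,
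\begin{equation}\label{eq:path}
\E^*[F_j(x_0)f(x_1)\cdots f(x_{n-1})F_l(x_n)]>0.
\end{equation}
For a fixed $\gamma$, pivots at distance less than $2$ from $x_0$ and from $x_n$ are less than $k$ apart, so they coincide. Hence the product in \eqref{eq:path} vanishes unless a certain closed walk $a',b,x_0,\dots,x_n,b'$ of length $k$ is red. This walk is a member of $\CC_k$ unless one of the following happens: $a'$ equals, or is at distance $1$ from, some $x_t$; $b$ or $b'$ takes one of finitely many positions on $S(x_0)$ or $S(x_n)$; or $|b-b'|=1$. These conditions confine $a'$ to a bounded semialgebraic set of dimension at most $1$, whose closure is null. So the expectation of the product is zero for all $\gamma$ outside a set of mean zero. This contradicts \eqref{eq:path} and proves \eqref{eq:claim2}.

By \eqref{eq:claim1} and $\bar F_j\le p$, the event $\{\bar F_j(c_j)>0\}$ has conditional probability at least $Q_j(c_j)$ given $\mathcal A$, wherever $p(c_j)>0$. These events are disjoint by \eqref{eq:claim2}. Therefore
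\[
\E^*\Bigl[\,\prod_jp(c_j)\Bigl(\sum_jQ_j(c_j)-1\Bigr)_+\Bigr]=0.
\]
If $\gamma$ has a pivot $a'$ near $a$, its contribution is $\E[f(a')\prod_jp(c_j)(\sum_jp(b_j')-1)_+]$, with $b_j'$ near $b_j$. By Lemma~\ref{lem:field} we may replace $f(a')$ by $p(a')$. So as $a'\to a$, this contribution tends to the expectation of the left side of \eqref{eq:pivot}. For every neighborhood of $a$, the set of such $\gamma$ has positive mean. Hence that expectation is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Suppose that $\phi$ has no monochromatic member of $\CC_k$, and let $p$ be as in Lemma~\ref{lem:pivot}. For a triangle $xyz$, apply the lemma with $(c_1,c_2,c_3)=(x,y,z)$, with $a\in S(y)$ tending to $x$, with $b_1=b_3=y$, and with $b_2$ tending to $z$. In the limit,
\[
p(x)^2p(y)p(z)\bigl(2p(y)+p(z)-1\bigr)_+=0
\]
almost surely. So almost surely $p<1/2$ at some vertex. The same argument for blue gives a vertex with $p>1/2$. By Fubini's theorem, $\operatorname{sign}(2p-1)$ is almost surely a weak coloring, and so it agrees almost everywhere with a zebra coloring.

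Call a closed walk $a,b_1,c_1,c_2,b_2$ with unit steps a \emph{pentagon} if $0<|a-c_j|<2$ for $j=1,2$. By Lemma~\ref{lem:pivot} with $m=2$, a given pentagon is almost surely not contained in $\{p>1/2\}$. Apply this to the translates of a countable dense set of pentagons. By Fubini's theorem, almost surely no red open strip of our zebra coloring contains a pentagon.

However, every open strip contains one. We may assume that the strip lies between $L_0\ni0,1$ and $L_1\ni\omega$. Adding an interior vector of the cone $W$ to a point of a curve $L_n$ gives a point strictly above $L_n$, and subtracting it gives a point strictly below. Let $w=e^{i\pi/6}$. Both $w-1$ and $\omega-w$ are interior to $W$, so $w$ and $w+1$ lie in the open strip. For small $\delta>0$, put
\[
a=\omega,\qquad b_1=\omega+e^{i(4\pi/3-\delta)},\qquad b_2=\omega+e^{i(5\pi/3+\delta)},\qquad c_1=b_1+w,
\]
and let $c_2$ be the point of $S(c_1)\cap S(b_2)$ near $w+1$. The short vectors $b_1$ and $b_2-1$ have arguments $5\pi/6-\delta/2$ and $\pi/6+\delta/2$. So $b_1,b_2,c_1,c_2$ lie in the open strip, and a small downward translation moves $a$ into it as well. This contradiction proves the theorem for odd $k$. The remaining cases are the straight strips for $k=3$ and the results of \cite{ALS,MS} for even $k$.
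\end{proof}

\section{Conclusions}

Theorem~\ref{thm:patterns} shows that $\R^2\xrightarrow{2}\CC_3\cup\mathcal F$ whenever the open strips of every zebra coloring contain a monochromatic member of $\mathcal F$. For example, every open strip contains a thin unit rhombus. This gives $\R^2\xrightarrow{2}\CC_3\cup\CC_4$, which is the computer-assisted step of \cite{MS}. Every open strip also contains the set $\ell_m$ of $m$ collinear points with unit gaps, so $\R^2\xrightarrow{2}\CC_3\cup\{\ell_m\}$ for every $m$. The questions from \cite{MS} of whether $\R^2\xrightarrow{2}\ell_4$ and whether $\R^2\xrightarrow{3}\CC_4$ are not settled here.

Two colors are best possible in Theorem~\ref{thm:cycles} for odd $k\le13$. Color half-open horizontal strips of width $1/2$ cyclically with three colors. A monochromatic unit segment then lies in one strip, so its horizontal length is in $(\sqrt3/2,1]$. A monochromatic cycle of length $2m+1$ would need $(m+1)\sqrt3/2<m$, that is, $m\ge7$. So the least number of colors that avoids $\CC_k$ is exactly $3$ for $k=5,7,9,11,13$.

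Averaging does not see patterns that occur with density zero. For this reason, our argument does not show that a non-measurable coloring without monochromatic triangles is itself a zebra coloring.

\begin{Problem}
Does Theorem~\ref{thm:zebra} hold without the assumption of measurability?
\end{Problem}

\end{document}
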